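\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\F}{\mathcal F}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\completion}[2]{\overline{#1}^{#2}}

\title{Tracially complete $C^*$-algebras of finite real rank}
\author{Claude}
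\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the real rank of a type II$_1$ factorial tracially complete $C^*$-algebra is either zero or infinite. It is finite exactly when tracially nuclear $^*$-homomorphisms into the algebra are classified by traces and, in the amenable case, exactly when the algebra is hyperfinite. Consequently, the uniform tracial completion of a unital separable nuclear $C^*$-algebra without finite dimensional representations is determined by the trace simplex whenever the real rank, the stable rank or the radius of comparison is finite. The same conclusion holds for the crossed product of every free action of a countably infinite amenable group on a compact metrisable space.
\end{abstract}

\maketitle

\section*{Overview of results}

Connes' theorem determines the von Neumann algebra that a nuclear $C^*$-algebra $A$ generates at a single trace (\cite{Co76}). Ozawa's uniform tracial completion $\completion{A}{T(A)}$ (\cite{Oz13}) records all traces at once, and one would like to know when it is determined by the simplex $T(A)$. Carri\'on, Castillejos, Evington, Gabe, Schafhauser, Tikuisis and White proved that this is so for unital separable nuclear $\mathcal Z$-stable $A$. More generally, they identified every separable amenable factorial tracially complete $C^*$-algebra $(\M,X)$ with property $\Gamma$ with a hyperfinite model $(\R_X,X)$ (\cite[Theorems A--C]{TC}).

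An example of Toms shows that some regularity hypothesis is needed (\cite{To26}). The weakest abstract hypotheses found so far come from the recent proofs of the Toms--Winter conjecture (\cite{OAI,EHSSTW,Th26}). They ask for a dimension-like invariant to take its least possible value, as with strict comparison or with real rank zero of the tracial ultrapower. We show that it is enough for such an invariant to be finite.

\begin{maintheorem}\label{thm:A}
Let $A$ be a unital separable nuclear $C^*$-algebra with $T(A)\neq\emptyset$ and with no non-zero finite dimensional representations. Suppose that at least one of the real rank, the stable rank and the radius of comparison of $A$ is finite. Then $A$ has uniform property $\Gamma$, and
\[
 \big(\completion{A}{T(A)},T(A)\big)\cong\big(\R_{T(A)},T(A)\big).
\]
In particular, two such algebras have isomorphic uniform tracial completions if and only if their trace simplices are affinely homeomorphic.
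\end{maintheorem}

Here isomorphism is that of tracially complete $C^*$-algebras. Since $\mathcal Z$-stable algebras have radius of comparison zero (\cite{Ro04,BRTTW}), this contains \cite[Theorem A]{TC}.

Behind Theorem \ref{thm:A} is a dichotomy which needs neither amenability nor separability. Call $(\M,X)$ \emph{uniformly diffuse} if for every finite set $\F\subseteq\M$ and $\epsilon>0$ there is a unitary $u\in\M$ with
\[
 |\tau(au)|<\epsilon,\qquad a\in\F,\ \tau\in X.
\]
The unitary is not asked to commute approximately with anything.

\begin{maintheorem}[Rank dichotomy]\label{thm:B}
For a type {\rm II}$_1$ factorial tracially complete $C^*$-algebra $(\M,X)$, the following are equivalent:
\begin{enumerate}
\item $\M$ has finite real rank;
\item the reduced power $\M^\omega$, or some $\|\cdot\|_{2,X}$-dense unital $C^*$-subalgebra of $\M$, has finite real rank, finite stable rank or finite radius of comparison;
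\item $(\M,X)$ is uniformly diffuse;
\item $\M$ has real rank zero and stable rank one, $T(\M)=X$, and projections $p,q\in\M$ satisfy $p\precsim q$ whenever $\tau(p)\leq\tau(q)$ for all $\tau\in X$.
\end{enumerate}
\end{maintheorem}

Any of these conditions can replace property $\Gamma$ in the structure and classification theorems of \cite{TC}.

\begin{maintheorem}[Structure and classification]\label{thm:C}
An amenable type {\rm II}$_1$ factorial tracially complete $C^*$-algebra $(\M,X)$ has property $\Gamma$ (equivalently, is McDuff, or is hyperfinite) if and only if $\M$ has finite real rank. If this holds and $\M$ is $\|\cdot\|_{2,X}$-separable, then $(\M,X)\cong(\R_X,X)$.
\end{maintheorem}

Without amenability, finite real rank is strictly weaker than property $\Gamma$, and even than having complemented partitions of unity (CPoU). For example, it holds for every trivial $W^*$-bundle whose fibre is a II$_1$ factor. It turns out to be the exact condition under which the classification of morphisms in \cite[Theorem D]{TC} is valid.

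\begin{maintheorem}[Classification of morphisms]\label{thm:D}
For a type {\rm II}$_1$ factorial tracially complete $C^*$-algebra $(\M,X)$, the following are equivalent:
\begin{enumerate}
\item $\M$ has finite real rank;
\item whenever $A$ is a unital separable $C^*$-algebra and $\gamma\colon X\to T(A)$ is a continuous affine map whose values are uniformly amenable, there is a unital $^*$-homomorphism $\phi\colon A\to\M$ with $\tau\circ\phi=\gamma(\tau)$ for all $\tau\in X$, and any two such maps are approximately unitarily equivalent in $\|\cdot\|_{2,X}$.
\end{enumerate}
\end{maintheorem}

Uniform diffuseness can be evident in situations where no rank is known to be finite. In a crossed product by a free action it is witnessed by the group elements.

\begin{maintheorem}\label{thm:E}
Let a countably infinite amenable group $G$ act freely on a non-empty compact metrisable space $\Omega$, and let $X$ be the simplex of invariant probability measures. Then $C(\Omega)\rtimes G$ has uniform property $\Gamma$, and its uniform tracial completion is $(\R_X,X)$.
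\end{maintheorem}

\tableofcontents

\section{Introduction}

We first compare these theorems with earlier work and then describe the two local-to-global arguments that prove them.

\subsection{Regularity hypotheses}

Uniform property $\Gamma$ was introduced in \cite{CETWW}. Two recent papers are closest to this one. OpenAI proved that a simple unital separable infinite dimensional nuclear stably finite $C^*$-algebra has uniform property $\Gamma$ if it has strict comparison, or if its uniform tracial ultrapower has real rank zero (\cite{OAI}). By work of Fu (\cite{Fu26}), the second case covers stable rank one. Evington, Hua, Schafhauser, Seth, Tikuisis and White proved that an amenable type II$_1$ factorial tracially complete $C^*$-algebra is hyperfinite if it has real rank zero and its projections are classified by continuous affine functions on the traces (\cite{EHSSTW}). The step from real rank zero to property $\Gamma$ is thus essentially known. What is new in Theorems \ref{thm:A} and \ref{thm:C} is that real rank zero follows from any finite bound on the ranks, or from uniform diffuseness.

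Other results use internal models. Vaccaro treats simple algebras of stable rank one with tracially locally finite nuclear dimension (\cite{Va26}), and Kessinger and Toms treat subhomogeneous approximations of subquadratic dimension growth (\cite{KT26}). Theorem \ref{thm:A} assumes no model. For crossed products, uniform property $\Gamma$ was known under the small boundary property (\cite{KS20}) and for minimal actions covered by the stable rank one results just mentioned. Theorem \ref{thm:E} needs no assumption on minimality, mean dimension or Rokhlin towers.

Under CPoU, the conclusions of Theorem \ref{thm:B}(iv) are due to \cite{TC} (comparison), Evington (traces, \cite{Ev25}), and Evington and Tikuisis (ranks, \cite{ET26}), and Theorem \ref{thm:D}(ii) is proved in \cite[Section 9]{TC}.

\subsection{Local-to-global: balancing}

The central problem is to push a self-adjoint contraction $h\in\M$ towards a symmetry, that is, a self-adjoint unitary. Near any one trace there is a perturbation which increases $\tau(h^2)$ to second order. Convex combinations of $n$ such perturbations may have too little variance, so we add them with weights $n^{-1/2}$. The cross terms must then be controlled at all traces simultaneously.

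We choose the summands one at a time, so that each pairs almost non-negatively with the gradient of a quartic potential. This greedy choice of signs is a standard device for balancing vectors (see \cite{Sp77}). Real rank zero would provide the sign of the gradient. Finite rank provides only a column $v\in\M^m$ of fixed length, with a lower bound on the determinant of $v^*v$ (Section \ref{sec:balancing}). The main point, Lemma \ref{lem:local}, is that matrix units in one fibre can be used to rearrange the entries of \emph{any} such column into a perturbation with a definite variance near that fibre. The length $m$ affects the size of the gain but not its sign, and iteration gives real rank zero (Theorem \ref{thm:rr0}).

\subsection{Local-to-global: relative commutants}

In Section \ref{sec:commutants} we start from real rank zero and study the commutant in $\M^\omega$ of a subalgebra with hyperfinite fibres. The technique used there appears in \cite{OAI} for nuclear algebras: scalar compressions give centred symmetries, these are summed with square root weights, and the sum is truncated using a fourth moment bound. We give a complete account, because we need a version without simplicity or nuclearity which also produces intertwiners. A maximality argument in the style of Connes and Popa (\cite{Co76,Po86}) then compares projections in the commutant. Section \ref{sec:classification} deduces the main theorems, following \cite[Section 9]{TC} for the existence of morphisms.

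\section{Traces and reduced powers}

This section fixes notation, lists the results we use from \cite{TC}, and proves some elementary estimates.

\subsection{Tracially complete \texorpdfstring{$C^*$}{C*}-algebras}

Traces are tracial states, $\pi_\tau$ is the GNS representation of $\tau$, and $\|a\|_{2,\tau}\coloneqq\tau(a^*a)^{1/2}$. A \emph{tracially complete $C^*$-algebra} $(\M,X)$ consists of a unital $C^*$-algebra and a non-empty compact convex set $X\subseteq T(\M)$ for which $\|\cdot\|_{2,X}\coloneqq\sup_{\tau\in X}\|\cdot\|_{2,\tau}$ is a norm making the unit ball complete. It is \emph{factorial} if $X$ is a face of $T(\M)$, and of \emph{type} II$_1$ if every $\pi_\tau(\M)''$ with $\tau\in X$ is. It is \emph{amenable} precisely when all these von Neumann algebras are semidiscrete (\cite[Theorem 1.2]{TC}). A trace $\tau$ on a unital separable $C^*$-algebra $A$ is \emph{uniformly amenable} precisely when $\pi_\tau(A)''$ is hyperfinite (\cite[Theorem 3.2.2]{Br06}).

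Write $\Aff(X)$ for the real continuous affine functions on $X$. Factoriality has the following consequences (\cite[Lemma 2.10, Theorem 2.3 and Proposition 2.7]{TC}).
\begin{itemize}
\item[(F1)] If $\tau\in X$ and $\sigma$ is a trace on $\pi_\tau(\M)''$, then $\sigma\circ\pi_\tau\in X$.
\item[(F2)] If $f\in\Aff(X)$ and $\epsilon>0$, there is a self-adjoint $a\in\M$ with $\|a\|\leq\|f\|+\epsilon$ and $\tau(a)=f(\tau)$ for all $\tau\in X$.
\end{itemize}

Throughout, $\omega$ is a free filter on $\mathbb N$. The reduced power $\M^\omega$ is the quotient of $\ell^\infty(\M)$ by the sequences with $\lim_{n\to\omega}\|a_n\|_{2,X}=0$, and $X^\omega$ is the closed convex hull of the limit traces. For the Fr\'echet filter we write $(\M^\infty,X^\infty)$. The pair $(\M^\omega,X^\omega)$ is tracially complete, and if $a\in\M^\omega$ is represented by self-adjoint elements $a_n$, then
\begin{equation}\label{eq:sup}
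 \sup_{\tau\in X^\omega}\tau(a)=\limsup_{n\to\omega}\ \sup_{\tau\in X}\tau(a_n)
\end{equation}
(\cite[Lemma 5.3 and Proposition 5.4]{TC}). Matrix amplification preserves factoriality and commutes with reduced powers (\cite[Propositions 3.18 and 5.8]{TC}).

By \eqref{eq:sup}, Kirchberg's \emph{$\epsilon$-test} (\cite[Lemma 5.1]{TC}) takes the following form. Consider countably many variables in $\M^\omega$ with prescribed norm bounds, and countably many conditions $\sup_{\tau\in X^\omega}\re\tau(P)\leq0$, where $P$ is a $^*$-polynomial in the variables with coefficients in $\M^\omega$. If any finitely many of the conditions can be met up to an arbitrarily small error, then all can be met exactly.

A factorial $(\M,X)$ has \emph{property $\Gamma$} if and only if each finite $\F\subseteq\M$ commutes with a symmetry $u\in\M^\omega$ such that $\tau(au)=0$ for $a\in\F$ and $\tau\in X^\omega$ (\cite[Proposition 5.23]{TC}).

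\subsection{Real rank zero}

We use the results of \cite{BP91} freely. Real rank zero passes to hereditary subalgebras, matrix algebras and quotients, and it implies that projections lift from quotients and that hereditary subalgebras have approximate units of projections. It also passes from $\M$ to $\ell^\infty(\M)$, by rounding finite spectra to a fixed grid, and hence to $\M^\omega$.

\begin{lemma}\label{lem:partial}
Let $p,q$ be projections in a unital $C^*$-algebra $B$ of real rank zero, let $b\in qBp$ be a contraction and let $\epsilon>0$. There is a partial isometry $v\in qBp$ with $\tau(v^*v)\geq\tau(b^*b)-\epsilon$ for all $\tau\in T(B)$.
\end{lemma}

\begin{proof}
Choose a projection $e\in\overline{b^*Bb}$ with $\|(1-e)b^*b\|\leq\epsilon$. As $b^*b$ is strictly positive in $\overline{b^*Bb}$, the element $eb^*be$ is invertible in $eBe$. Put $v\coloneqq be(eb^*be)^{-1/2}$, so that $v^*v=e$.
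\end{proof}

\subsection{Averaging and truncation}

The first lemma is a form of the Hahn--Banach argument used in \cite{Oz13} and \cite[Lemma 4.7]{TC}.

\begin{lemma}\label{lem:minimax}
Let $X$ be a compact convex set, $\mathcal G\subseteq\Aff(X)$ and $\ell\in\Aff(X)$. Suppose that for each $\tau\in X$ some $f\in\mathcal G$ has $f(\tau)>\ell(\tau)$. Then there are $f_1,\dots,f_n\in\mathcal G$, not necessarily distinct, with $\frac1n\sum_jf_j>\ell$ on $X$.
\end{lemma}

\begin{proof}
If the convex hull of $\mathcal G-\ell$ missed the open cone of strictly positive functions, separation would give a state on $\Aff(X)$ which is non-positive on $\mathcal G-\ell$. States on $\Aff(X)$ are point evaluations, so this is impossible. Since the cone is open, the convex coefficients can be taken rational.
\end{proof}

From now on, $\chi(t)\coloneqq\max\{-1,\min\{t,1\}\}$ for $t\in\mathbb R$.

\begin{lemma}\label{lem:estimates}
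Let $\tau$ be a trace on a unital $C^*$-algebra $B$ and let $s\in B$ be self-adjoint.
\begin{enumerate}
\item If $x\in B$ is self-adjoint and $\|x\|\leq n^{-1/2}$ with $n\in\mathbb N$, then
\[
 \tau((s+x)^4)+2\leq\big(1+\tfrac4n\big)\big(\tau(s^4)+2\big)+4\tau(s^3x).
\]
\item If $0<\delta\leq1$ and $x\coloneqq\chi(\delta s)$, then for $a\in B$ and contractions $b_1,b_2\in B$,
\begin{align*}
 |\tau(ax)-\delta\tau(as)|&\leq\delta^4\|a\|\tau(s^4),\\
 \|b_1xb_2\|_{2,\tau}^2&\geq\tfrac12\delta^2\|b_1sb_2\|_{2,\tau}^2-\delta^4\tau(s^4),\\
 \|[a,x]\|_{2,\tau}&\leq\|[a,s]\|_{2,\tau}.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $t\coloneqq\|s\|_{2,\tau}$. The terms of degree at least two in $x$ contribute at most $(6t^2+4t+1)/n$, and $6t^2+4t+1\leq4t^4+7\leq4\tau(s^4)+7$.

(ii) The element $r\coloneqq x-\delta s$ satisfies $|r|\leq\delta^4s^4$ and $r^2\leq\delta^4s^4$. This gives the first two inequalities, using $\|\xi+\eta\|^2\geq\frac12\|\xi\|^2-\|\eta\|^2$ for the second. For the third, let $\nu$ be the joint spectral measure, at the vector $a\in L^2(B,\tau)$, of left and right multiplication by $s$. Then $\|[a,g(s)]\|_{2,\tau}^2=\int|g(\alpha)-g(\beta)|^2\,d\nu(\alpha,\beta)$ for continuous $g$, and $\chi(\delta\,\cdot)$ is $1$-Lipschitz.
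\end{proof}

\section{Balancing}\label{sec:balancing}

Here we isolate a single consequence of the various hypotheses in Theorem \ref{thm:B}. Elements of $A^m$ are regarded as columns, so that $a^*v=\sum_ia_i^*v_i$ and $\|v\|=\|v^*v\|^{1/2}$.

\begin{definition}\label{def:balanced}
Let $A$ be a unital $C^*$-algebra and let $X\subseteq T(A)$ be non-empty, compact and convex. We call $(A,X)$ \emph{balanced} if there are $m\in\mathbb N$ and $C\geq0$ such that for every $a\in A^m$ and $\epsilon\in(0,1)$ there is a contraction $v\in A^m$ with
\begin{equation}\label{eq:balanced}
 \re\tau(a^*v)\geq-\epsilon\quad\text{and}\quad\tau\big(\log(v^*v+\epsilon)\big)\geq-C,\qquad\tau\in X.
\end{equation}
\end{definition}

A uniformly diffuse algebra is balanced, with $m=1$ and $C=0$.

Recall that $A$ has real rank at most $m-1$ if the self-adjoint $m$-tuples $(h_i)$ with $\sum_ih_i^2$ invertible are dense among all self-adjoint $m$-tuples. Finite stable rank implies finite real rank (\cite[Proposition 1.2]{BP91}). We use the radius of comparison of \cite{BRTTW}. If it is finite, there is $r>0$ such that positive matrices $x,y$ over $A$ satisfy $x\precsim y$ whenever $y$ is full and $d(x)+r<d(y)$ for all normalised lower semicontinuous dimension functions $d$.

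\begin{proposition}\label{prop:ranks}
If a unital $C^*$-algebra $A$ has finite real rank, finite stable rank or finite radius of comparison, then $(A,X)$ is balanced for every $X$ as in Definition \ref{def:balanced}.
\end{proposition}

\begin{proof}
Suppose first that the real rank is at most $m-1$. Given $a\in A^m$ and $\epsilon$, choose self-adjoint $h_1,\dots,h_m$ such that $\sum_i\|h_i-\re a_i\|<\epsilon$ and $k\coloneqq(\sum_ih_i^2)^{1/2}$ is invertible. Define $u,y\in A^m$ by $u_i\coloneqq h_ik^{-1}$ and $y_i\coloneqq\re u_i$. Then $u^*u=1$ and $\|y_i\|\leq1$. For any trace $\tau$,
\[
 \re\tau(a^*y)=\sum_i\tau\big((\re a_i)y_i\big)\geq\sum_i\tau(h_iy_i)-\epsilon=\tau(k)-\epsilon\geq-\epsilon.
\]
With $b\coloneqq\sum_ih_ik^{-1}h_i\geq0$, we have
\[
 2y^*u=\sum_i(u_i^*+u_i)u_i=1+bk^{-1}=k^{1/2}\big(1+k^{-1/2}bk^{-1/2}\big)k^{-1/2}.
\]
The Fuglede--Kadison determinant $\Delta(x)\coloneqq\exp\tau(\log|x|)$ is multiplicative on invertible elements and monotone on positive ones (\cite{FK52}). Hence $y^*u$ is invertible and $\Delta(y^*u)\geq\frac12$. Since $y^*y\geq(y^*u)(y^*u)^*$, we get $\Delta(y^*y)\geq\frac14$. Thus $v\coloneqq m^{-1/2}y$ satisfies \eqref{eq:balanced} with $C=\log(4m)$.

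Now suppose that the radius of comparison is finite. Take $r$ as above and $m>r+2$. Given $a\in A^m$ and $\epsilon$, let $b\coloneqq(\epsilon^2-aa^*)_+\in M_m(A)$. As $b+aa^*$ is invertible and $aa^*\precsim1_A$, we have $d(b)\geq m-1$ for every normalised dimension function $d$. In particular, if $J$ is the ideal generated by the entries of $b$, then $A/J$ has no traces, so every trace on $A$ has norm one on $J$. Choose $\eta>0$ with $2\eta\log\epsilon\geq-1$. By Dini's theorem there is a positive contraction $e\in J$ with $\tau(1-e)\leq\eta$ on $X$. Put $c\coloneqq(1-2e)_+$. Then $b\oplus c$ is full, and the rank $d_\tau(c)\coloneqq\lim_n\tau(c^{1/n})$ is at most $2\eta$ on $X$.

It follows that $1_A\precsim b\oplus c$, so there are $x\in A^m$ and $x'\in A$ with $x^*bx+x'^*cx'=1$. The column $v\coloneqq b^{1/2}x$ is a contraction, and $\|a^*v\|\leq\epsilon$ because $b^{1/2}aa^*b^{1/2}\leq\epsilon^2b$. Finally, $d_\tau(1-v^*v)\leq2\eta$, which gives $\tau(\log(v^*v+\epsilon))\geq2\eta\log\epsilon\geq-1$.
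\end{proof}

\begin{lemma}\label{lem:transfer}
A tracially complete $C^*$-algebra $(\M,X)$ is balanced if $(\M^\omega,X^\omega)$ is balanced, or if some $\|\cdot\|_{2,X}$-dense unital $C^*$-subalgebra is balanced with respect to the restrictions of the traces in $X$.
\end{lemma}

\begin{proof}
In the first case, solve \eqref{eq:balanced} in $\M^\omega$ with tolerance $\epsilon/2$ and lift the solution to a sequence of contractions. By \eqref{eq:sup}, some term solves \eqref{eq:balanced} with tolerance $\epsilon$ and constant $C+1$. In the second case, choose a column $a'$ over the subalgebra with $\sum_i\|a_i-a_i'\|_{2,X}<\epsilon/2$, and solve \eqref{eq:balanced} for $a'$ with tolerance $\epsilon/2$.
\end{proof}

\section{Balancing implies real rank zero}\label{sec:rr0}

In this section $(\M,X)$ is a balanced type II$_1$ factorial tracially complete $C^*$-algebra, with constants $m$ and $C$. For a self-adjoint contraction $h\in\M$, put
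\[
 \theta(h)\coloneqq\sup_{\tau\in X}\tau(1-h^2).
\]
This vanishes exactly when $h$ is a symmetry. We construct perturbations adapted to a single trace in Section \ref{sec:local} and combine them in Section \ref{sec:global}.

\subsection{Perturbations at a single trace}\label{sec:local}

The essential feature of the next lemma is that $f$ is chosen before $g$.

\begin{lemma}\label{lem:local}
For every $\theta_0\in(0,1)$ there are $c,K>0$ with the following property. Let $h\in\M$ be a self-adjoint contraction with $\theta\coloneqq\theta(h)\geq\theta_0$, let $d\coloneqq(1-|h|)^{1/2}$, and let $\tau_0\in X$. Then there is $f\in\Aff(X)$ such that
\begin{enumerate}
\item $f(\tau_0)>c-K\big(\theta-\tau_0(1-h^2)\big)$, and
\item for every self-adjoint $g\in\M$ and $\epsilon>0$, there is a self-adjoint contraction $x\in\M$ with
\[
 \tau(gx)\geq-\epsilon\quad\text{and}\quad\|dxd\|_{2,\tau}^2\geq f(\tau),\qquad\tau\in X.
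\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an integer $k\geq8/\theta_0$ and put $R\coloneqq mk^2$ and $\beta\coloneqq1/(3R)$. Choose $t\in(0,1)$ with $\beta\log(1/t)\geq C+\log2$. Let $\mathcal V$ be the set of contractions $v\in\M^m$ with $\tau(\log(v^*v+t))\geq-C$ for all $\tau\in X$. It contains every solution of \eqref{eq:balanced} with tolerance at most $t$.

If $v\in\mathcal V$ and $P\in\pi_\tau(\M)''$ is the spectral projection of $v^*v$ for $[0,t]$, then $\log(v^*v+t)\leq\log2+P\log t$, so $\tau(P)\leq\beta$. Since $v^*v\geq t(1-P)$, every positive contraction $e\in\M$ satisfies
\begin{equation}\label{eq:nondeg}
 \tau(v^*ve)\geq t(\tau(e)-\beta),\qquad v\in\mathcal V,\ \tau\in X.
\end{equation}

We first work in $N\coloneqq\pi_{\tau_0}(\M)''$, omitting $\pi_{\tau_0}$ from the notation. Let $E$ be the centre-valued trace of $N$. By (F1), $E(1-h^2)\leq\theta$. Let $z$ be the spectral projection of $E(1-h^2)$ for $[\theta_0/2,1]$. Then $\theta-E(1-h^2)\geq\frac12\theta_0(1-z)$, and so
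\begin{equation}\label{eq:z}
 \tau_0(1-z)\leq\frac2{\theta_0}\big(\theta-\tau_0(1-h^2)\big).
\end{equation}
Let $q$ be the spectral projection of $d^2$ for $[\theta_0/8,1]$. As $1-h^2\leq2d^2$, we have $1-h^2\leq q+\theta_0/4$, whence $E(q)\geq\frac14\theta_0z\geq\frac2kz$. Because $N$ is of type II$_1$, it contains a unital system of $k\times k$ matrix units $(e_{ij})$, and after a unitary conjugation we may assume that $z(e_{11}+e_{22})\leq q$.

Let $\Lambda\coloneqq\{1,\dots,m\}\times\{1,\dots,k\}$. Dividing $e_{22}$ into $mk$ equivalent pieces gives a projection $e$ with $E(e)=1/R$ and elements $w_\lambda\in Ne_{22}$, for $\lambda\in\Lambda$, with $w_\lambda w_{\lambda'}^*=\delta_{\lambda,\lambda'}e$. Let $d'$ be the inverse of $dq$ in $qNq$, so $\|d'\|\leq\sqrt k$, and put
\[
 y_i\coloneqq zd'e_{1i},\qquad r_\lambda\coloneqq zw_\lambda d'.
\]
Then $dy_i=ze_{1i}$ and $r_\lambda d=zw_\lambda$. Therefore the elements
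\begin{equation}\label{eq:defects}
 1-\sum_{i=1}^ky_i^*d^2y_i,\qquad\delta_{\lambda,\lambda'}e-r_\lambda d^2r_{\lambda'}^*,\qquad r_\lambda d^2y_i
\end{equation}
are equal to $1-z$, $\delta_{\lambda,\lambda'}(1-z)e$ and $0$, respectively. The sum of their squared $2$-norms is at most $2\tau_0(1-z)$.

Let $\eta>0$ be a tolerance, specified below. By Kaplansky's density theorem, we may replace $y_i$ and $r_\lambda$ by elements of $\M$ of norm at most $\sqrt k$, and $e$ by a positive contraction in $\M$, so that
\begin{equation}\label{eq:rho}
 \tau_0(e)>2\beta\quad\text{and}\quad\rho(\tau_0)<2\tau_0(1-z)+\eta.
\end{equation}
Here $\rho(\tau)$ denotes the sum of $\|\cdot\|_{2,\tau}^2$ over the elements \eqref{eq:defects}, now formed in $\M$. Note that $\rho\in\Aff(X)$.

For $v\in\mathcal V$, define
\[
 T(v)\coloneqq\sum_{(\mu,i)\in\Lambda}y_iv_\mu r_{\mu,i}\quad\text{and}\quad x(v)\coloneqq\frac{T(v)+T(v)^*}{2R}.
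\]
As $\|T(v)\|\leq R$, the element $x(v)$ is a self-adjoint contraction. For every $\tau\in X$,
\begin{align*}
 \|dT(v)d\|_{2,\tau}^2&=\sum_{(\mu,i),(\nu,j)}\tau\big(v_\nu^*(y_j^*d^2y_i)v_\mu(r_{\mu,i}d^2r_{\nu,j}^*)\big),\\
 \tau\big((dT(v)d)^2\big)&=\sum_{(\mu,i),(\nu,j)}\tau\big(y_iv_\mu(r_{\mu,i}d^2y_j)v_\nu r_{\nu,j}d^2\big).
\end{align*}
In the first sum, replace $r_{\mu,i}d^2r_{\nu,j}^*$ by $\delta_{\mu,\nu}\delta_{i,j}e$, and then replace $\sum_iy_i^*d^2y_i$ by $1$. The result is $\tau(v^*ve)$. In the second sum, replace $r_{\mu,i}d^2y_j$ by $0$. By the Cauchy--Schwarz inequality, the total error is at most $L\rho(\tau)^{1/2}$ for a constant $L>0$ depending only on $m$ and $k$. Using \eqref{eq:nondeg}, we obtain
\begin{align*}
 2R^2\|dx(v)d\|_{2,\tau}^2&=\|dT(v)d\|_{2,\tau}^2+\re\tau\big((dT(v)d)^2\big)\\
 &\geq t(\tau(e)-\beta)-L\rho(\tau)^{1/2}\\
 &\geq t(\tau(e)-\beta)-\frac{t\beta}4-\frac{L^2}{t\beta}\rho(\tau).
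\end{align*}
Define $f\in\Aff(X)$ by letting $2R^2f(\tau)$ be the last line, which does not depend on $v$. Take $\eta\coloneqq t^2\beta^2/(4L^2)$. Then \eqref{eq:z} and \eqref{eq:rho} give (i) with
\[
 c\coloneqq\frac{t\beta}{4R^2}\quad\text{and}\quad K\coloneqq\frac{2L^2}{R^2t\beta\theta_0}.
\]
These constants depend only on $\theta_0$, $m$ and $C$.

For (ii), define $a\in\M^m$ by $a_\mu^*\coloneqq R^{-1}\sum_ir_{\mu,i}\,g\,y_i$, so that $\tau(gx(v))=\re\tau(a^*v)$. Choose $v$ as in \eqref{eq:balanced} with tolerance $\min\{\epsilon,t\}$, and let $x\coloneqq x(v)$.
\end{proof}

\subsection{From perturbations to symmetries}\label{sec:global}

\begin{lemma}\label{lem:descent}
Let $h\in\M$ be a self-adjoint contraction and $\theta_0\in(0,1)$. There is a self-adjoint contraction $h'\in\M$ with $\theta(h')<\theta_0$ such that $h'b=hb$ whenever $b\in\M$ and $hb=\pm b$.
\end{lemma}

\begin{proof}
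Take $c$ and $K$ from Lemma \ref{lem:local}, and define $\delta>0$ by $\delta^2\coloneqq\min\{1,2/K,c/1320\}$. Suppose that $\theta\coloneqq\theta(h)\geq\theta_0$ and put $d\coloneqq(1-|h|)^{1/2}$. We will find a self-adjoint $s\in\M$ such that $h'\coloneqq h+d\chi(\delta s)d$ satisfies
\begin{equation}\label{eq:gain}
 \theta(h')\leq\theta-c\delta^2/4.
\end{equation}
This $h'$ is a contraction, since $h-d^2\leq h'\leq h+d^2$. If $hb=\pm b$, then $db=0$ and so $h'b=hb$. As the gain in \eqref{eq:gain} is independent of $h$, finitely many repetitions prove the lemma.

By Lemmas \ref{lem:minimax} and \ref{lem:local}, there are $f_1,\dots,f_n\in\Aff(X)$, each satisfying Lemma \ref{lem:local}(ii), such that
\begin{equation}\label{eq:average}
 \frac1n\sum_{j=1}^nf_j(\tau)>c-K\big(\theta-\tau(1-h^2)\big),\qquad\tau\in X.
\end{equation}
For $0\leq j\leq n$, put $\lambda_j\coloneqq3\delta^4(1+4/n)^{n-j}$ and
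\[
 \Phi_{j,\tau}(s)\coloneqq2\delta\tau(hd^2s)+\tfrac12\delta^2\|dsd\|_{2,\tau}^2-\lambda_j\big(\tau(s^4)+2\big).
\]
We define self-adjoint elements $s_j$ recursively, starting from $s_0\coloneqq0$. Given $s_{j-1}$, consider the self-adjoint element
\[
 g_j\coloneqq2\delta hd^2+\delta^2d^2s_{j-1}d^2-4\lambda_js_{j-1}^3.
\]
Choose a self-adjoint contraction $x_j$ with $\tau(g_jx_j)\geq-\delta^4n^{-1/2}$ and $\|dx_jd\|_{2,\tau}^2\geq f_j(\tau)$ for all $\tau\in X$, and put $s_j\coloneqq s_{j-1}+n^{-1/2}x_j$. Expanding the square and using Lemma \ref{lem:estimates}(i) gives
\begin{align*}
 \Phi_{j,\tau}(s_j)-\Phi_{j-1,\tau}(s_{j-1})&\geq n^{-1/2}\tau(g_jx_j)+\frac{\delta^2}{2n}\|dx_jd\|_{2,\tau}^2\\
 &\geq\frac{\delta^2}{2n}f_j(\tau)-\frac{\delta^4}n.
\end{align*}
We have $\Phi_{0,\tau}(0)\geq-6\exp(4)\delta^4$ and $6\exp(4)+1<330$. Summing over $j$ and using \eqref{eq:average}, we find that $s\coloneqq s_n$ satisfies
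\begin{align*}
 \Phi_{n,\tau}(s)&\geq\tfrac12\delta^2\Big(c-K\big(\theta-\tau(1-h^2)\big)\Big)-330\delta^4\\
 &\geq\tfrac14c\delta^2-\big(\theta-\tau(1-h^2)\big)
\end{align*}
for all $\tau\in X$. On the other hand, Lemma \ref{lem:estimates}(ii) gives
\[
 \tau(h'^2)-\tau(h^2)=2\tau\big(hd^2\chi(\delta s)\big)+\|d\chi(\delta s)d\|_{2,\tau}^2\geq\Phi_{n,\tau}(s).
\]
Together these yield $\tau(1-h'^2)\leq\theta-c\delta^2/4$, which is \eqref{eq:gain}.
\end{proof}

Completeness now turns these $2$-norm approximations into a statement about the operator norm. For algebras with CPoU, the conclusion below is due to Evington and Tikuisis (\cite{ET26}).

\begin{theorem}\label{thm:rr0}
A balanced type {\rm II}$_1$ factorial tracially complete $C^*$-algebra has real rank zero.
\end{theorem}

\begin{proof}
Let $a\in\M$ be self-adjoint and $\epsilon>0$. Put $b_\pm\coloneqq(\pm a-\epsilon)_+$ and $h_0\coloneqq\chi(a/\epsilon)$. We construct self-adjoint contractions $h_n$ with
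\[
 h_nb_\pm=\pm b_\pm,\qquad\theta(h_n)\leq4^{-n},\qquad\|h_{n+1}-h_n\|_{2,X}\leq5\cdot2^{-n}.
\]
Given $h_n$, let $c_\pm\coloneqq(\pm2h_n-1)_+$ and $c\coloneqq c_++c_-$. Then $c_\pm b_\pm=b_\pm$ and $\chi(2h_n)c_\pm=\pm c_\pm$. Lemma \ref{lem:descent}, applied to $\chi(2h_n)$, gives $h_{n+1}$ with $\theta(h_{n+1})\leq4^{-n-1}$ and $h_{n+1}c_\pm=\pm c_\pm$. In particular, $h_{n+1}b_\pm=\pm b_\pm$. Moreover,
\[
 h_{n+1}-h_n=(h_{n+1}-h_n)(1-c)+(c_+-c_--h_nc).
\]
By functional calculus, $0\leq1-c\leq2(1-h_n^2)$ and $|c_+-c_--h_nc|\leq1-h_n^2$. Hence $\|h_{n+1}-h_n\|_{2,X}\leq5\|1-h_n^2\|_{2,X}\leq5\cdot2^{-n}$.

The $h_n$ converge in $\|\cdot\|_{2,X}$ to a symmetry $u\in\M$ with $ub_\pm=\pm b_\pm$. The self-adjoint element $b_+-b_-+\epsilon u=u(b_++b_-+\epsilon)$ is invertible and lies within $2\epsilon$ of $a$ in norm.
\end{proof}

\section{Relative commutants in reduced powers}\label{sec:commutants}

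In this section $(\M,X)$ is a type II$_1$ factorial tracially complete $C^*$-algebra of real rank zero. We prove a local-to-global principle (Proposition \ref{prop:glue}) and use it to construct and compare projections in relative commutants.

For $\tau\in X^\omega$, put $N_\tau\coloneqq\pi_\tau(\M^\omega)''$. This finite von Neumann algebra contains $\pi_{\tau|_\M}(\M)''$ unitally, so it is of type II$_1$. We do not yet know that $\M^\omega$ is factorial.

\subsection{Centred symmetries}

The compression argument in the last paragraph of the next proof is as in \cite{OAI}. The halving step there uses full projections of small trace, and we replace these by a theorem of Perera and R\o rdam (\cite[Proposition 5.7]{PR04}). It states that a unital $C^*$-algebra of real rank zero with no non-zero representation of dimension less than $n$ has a unital finite dimensional subalgebra whose simple summands all have matrix size at least $n$.

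\begin{lemma}[cf.\ \cite{OAI}]\label{lem:centred}
Let $p\in\M^\omega$ be a projection and let $S\subseteq\M^\omega$ be norm separable. There is a self-adjoint $w\in\M^\omega$ with $w^2=p$ and $\tau(aw)=0$ for all $a\in S$ and $\tau\in X^\omega$.
\end{lemma}

\begin{proof}
First let $S=\{1\}$. Fix $n\geq2$, put $B\coloneqq p\M^\omega p$, and let $I$ be the intersection of the kernels of the representations of $B$ of dimension less than $n$. The quotient $B/I$ is subhomogeneous, while the weak closure of $\pi_\tau(B)$ is a corner of $N_\tau$ and so has no type I summand. Thus $\|\tau|_I\|=\tau(p)$ for all $\tau\in X^\omega$. By Dini's theorem and real rank zero, there is a projection $q_0\in I$ with $\tau(p-q_0)<1/n$ on $X^\omega$.

Let $J\subseteq I$ be the ideal generated by $q_0$. Its spectrum $\hat J$ is compact and consists of representations of dimension at least $n$. For a projection $q\in J$, the set $\{\pi\in\hat J:\operatorname{rank}\pi(q)\geq n\}$ is open (see \cite[3.3.7 and 3.5.9]{Di77}). These sets cover $\hat J$, as $J$ has an approximate unit of projections. Choose $q_1,\dots,q_l$ giving a finite subcover, and a projection $q\in J$ with $\|(1-q)q_i\|<1$ for $0\leq i\leq l$. Then $q_i\precsim q$ for all $i$. Hence $\tau(p-q)<1/n$ on $X^\omega$, and $qBq$ has no non-zero representation of dimension less than $n$.

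In the subalgebra of $qBq$ given by Perera and R\o rdam, choose a symmetry whose normalised trace in each summand has modulus at most $1/n$. Adding $p-q$ gives a symmetry of $B$ whose trace has modulus at most $2/n$ on $X^\omega$. The $\epsilon$-test finishes the case $S=\{1\}$.

In general, by the $\epsilon$-test it suffices to treat finitely many self-adjoint $a_1,\dots,a_l$ up to an error $\epsilon$. Approximate $pa_1p$ by an element of $B$ with finite spectrum, then do the same for the compression of $a_2$ to each resulting spectral projection, and continue. This gives a finite partition $p=\sum_jp_j$ and scalars $\alpha_{ij}$ with $\|p_ja_ip_j-\alpha_{ij}p_j\|<\epsilon$. Choose self-adjoint $w_j$ with $w_j^2=p_j$ and $\tau(w_j)=0$ on $X^\omega$. Then $w\coloneqq\sum_jw_j$ has $|\tau(a_iw)|\leq\epsilon\sum_j\tau(p_j)\leq\epsilon$.
\end{proof}

The following lifting argument is standard.

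\begin{lemma}\label{lem:lift}
Let $\tau\in X^\omega$ and let $B\subseteq N_\tau$ be a finite dimensional $C^*$-subalgebra. There are $^*$-homomorphisms $\phi_n\colon B\to\M^\omega$, not necessarily unital, with $\|\pi_\tau(\phi_n(b))-b\|_{2,\tau}\to0$ for all $b\in B$.
\end{lemma}

\begin{proof}
By Kaplansky's density theorem, $\ell^\infty(\M^\omega)$ maps onto the quotient of $\ell^\infty(N_\tau)$ by the $\|\cdot\|_{2,\tau}$-null sequences. Projectivity of the cone over $B$ (\cite{Lo97}) therefore gives c.p.c.\ order zero maps $\psi_n\colon B\to\M^\omega$ with the stated convergence.

Let $(e^{(k)}_{ij})$ be matrix units for $B$. Suppressing the dependence on $n$, put $c_k\coloneqq\psi_n(e_{11}^{(k)})$. Choose a projection $p_k$ in the hereditary subalgebra generated by $(2c_k-1)_+$ with $\|(1-p_k)(2c_k-1)_+\|<1/n$. Put
\[
 u_i^{(k)}\coloneqq\psi_n(e_{i1}^{(k)})\max\{c_k,\tfrac12\}^{-1}p_k.
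\]
The order zero relations give $u_i^{(k)*}u_j^{(l)}=\delta_{k,l}\delta_{i,j}p_k$, so $\phi_n(e_{ij}^{(k)})\coloneqq u_i^{(k)}u_j^{(k)*}$ defines a $^*$-homomorphism. Under $\pi_\tau$, both $\min\{2c_k,1\}$ and $(2c_k-1)_+$ converge to $e_{11}^{(k)}$ in $2$-norm. Since $p_k=p_k\min\{2c_k,1\}$, so does $p_k$. Hence $\pi_\tau(u_i^{(k)})\to e_{i1}^{(k)}$.
\end{proof}

\subsection{A local-to-global principle}

For the rest of this section, fix a norm separable unital $C^*$-subalgebra $D\subseteq\M^\omega$ such that $D_\tau\coloneqq\pi_\tau(D)''$ is hyperfinite for every $\tau\in X^\omega$, and write $\Q\coloneqq\M^\omega\cap D'$.

\begin{proposition}\label{prop:glue}
Let $b_1,b_2\in\M^\omega$ be contractions and let $c\in\M^\omega$ be self-adjoint. Suppose that for every $\tau\in X^\omega$ and every unital finite dimensional $C^*$-subalgebra $B\subseteq D_\tau$, there is a self-adjoint contraction $y\in N_\tau\cap B'$ such that
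\begin{enumerate}
\item $B$, $y$, $\pi_\tau(b_1)$ and $\pi_\tau(b_2)$ generate a hyperfinite von Neumann algebra, and
\item $\|\pi_\tau(b_1)y\pi_\tau(b_2)\|_{2,\tau}^2\geq\tau(c)$.
\end{enumerate}
Then for every countable $S\subseteq\M^\omega$ and $0<\delta\leq1$, there is a self-adjoint contraction $x\in\Q$ such that, for all $a\in S$ and $\tau\in X^\omega$,
\[
 |\tau(ax)|\leq110\delta^4\|a\|\quad\text{and}\quad\|b_1xb_2\|_{2,\tau}^2\geq\tfrac12\delta^2\tau(c)-110\delta^4.
\]
\end{proposition}

\begin{proof}
Fix a finite set $\F\subseteq D$ of contractions and $\epsilon\in(0,1)$, and consider the quadratic forms
\[
 \Psi_\tau(x)\coloneqq\|b_1xb_2\|_{2,\tau}^2-\epsilon^{-1}\sum_{a\in\F}\|[a,x]\|_{2,\tau}^2.
\]
Their coefficients lie in $\mathcal G\coloneqq\F\cup\{b_1,b_2\}$. Suppose that each $b\in\mathcal G$ is replaced by a contraction $\bar b$, and put $\rho(\tau)\coloneqq\sum_{b\in\mathcal G}\|b-\bar b\|_{2,\tau}^2$. Then the value of $\Psi_\tau$ at any contraction changes by at most $L\rho(\tau)^{1/2}$, where $L$ depends only on $|\F|$ and $\epsilon$.

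Fix $\tau_0\in X^\omega$ and $\eta>0$. Choose a unital finite dimensional $B\subseteq D_{\tau_0}$ whose unit ball contains $\pi_{\tau_0}(\F)$ up to $\eta$ in $2$-norm, and take $y$ from the hypothesis. Evaluating the form in $N_{\tau_0}$, we have $\Psi_{\tau_0}(y)\geq\tau_0(c)-4|\F|\eta^2/\epsilon$. By (i) and Lemma \ref{lem:lift}, there is a finite dimensional $C^*$-algebra $F\subseteq\M^\omega$ containing a self-adjoint contraction $\bar y$ and contractions $\bar b$, for $b\in\mathcal G$, whose images in $N_{\tau_0}$ are within $2\eta$ of $y$ and $\pi_{\tau_0}(b)$ in $2$-norm. Define $f\in\Aff(X^\omega)$ by
\[
 f(\tau)\coloneqq\Psi_\tau(\bar y)-\epsilon-L^2\rho(\tau)/\epsilon.
\]
If $\eta$ is small enough, then $f(\tau_0)>\tau_0(c)-2\epsilon$.

Suppose that $w\in\M^\omega\cap F'$ is self-adjoint with $w^2=1_F$. Then $\bar yw$ is a self-adjoint contraction, and the form with coefficients $\bar b$ takes the same value at $\bar yw$ as at $\bar y$. Hence
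\[
 \Psi_\tau(\bar yw)\geq\Psi_\tau(\bar y)-2L\rho(\tau)^{1/2}\geq f(\tau),\qquad\tau\in X^\omega.
\]
We can also arrange that $\tau(a\bar yw)=0$ for all $\tau\in X^\omega$ and all $a$ in any given norm separable set. To do so, take matrix units $(e_{ij}^{(k)})$ for $F$ and put $w\coloneqq\sum_{k,i}e_{i1}^{(k)}w_ke_{1i}^{(k)}$, where $w_k$ is given by Lemma \ref{lem:centred} for the projection $e_{11}^{(k)}$ and the elements $e_{1i}^{(k)}a\bar ye_{i1}^{(k)}$.

Now let $\tau_0$ vary. By Lemma \ref{lem:minimax}, there are functions $f_1,\dots,f_n$ constructed in this way whose average exceeds $\tau(c)-2\epsilon$ at every $\tau\in X^\omega$. Choose self-adjoint contractions $x_1,\dots,x_n$ in turn so that, for all $\tau\in X^\omega$, we have $\Psi_\tau(x_j)\geq f_j(\tau)$ and
\[
 \tau(ax_j)=0,\qquad a\in C^*(D,S,b_1,b_2,x_1,\dots,x_{j-1}).
\]
Put $s\coloneqq n^{-1/2}\sum_jx_j$. Then $\tau(as)=0$ for $a\in S$. All quadratic cross terms vanish, so $\tau(s^2)\leq1$ and $\Psi_\tau(s)>\tau(c)-2\epsilon$. It follows that
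\[
 \|b_1sb_2\|_{2,\tau}^2\geq\tau(c)-2\epsilon\quad\text{and}\quad\sum_{a\in\F}\|[a,s]\|_{2,\tau}^2\leq\epsilon(3+\|c\|).
\]
When Lemma \ref{lem:estimates}(i) is applied to the partial sums of $s$, its last term vanishes, so $\tau(s^4)\leq2\exp(4)\leq110$. Lemma \ref{lem:estimates}(ii) now shows that $\chi(\delta s)$ satisfies the required inequalities, and commutes with $\F$, up to errors tending to zero with $\epsilon$. Apply the $\epsilon$-test.
\end{proof}

\subsection{Projections in relative commutants}

\begin{proposition}\label{prop:symmetry}
Let $h\in\Q$ be a self-adjoint contraction and let $S\subseteq\M^\omega$ be countable. There is a symmetry $u\in\Q$ with $\tau(au)=\tau(ah)$ for all $a\in S$ and $\tau\in X^\omega$.
\end{proposition}

\begin{proof}
Fix $\eta\in(0,1)$ and $\delta>0$ with $330\delta^2\leq\eta^2/16$. We define self-adjoint contractions $h_j\in\Q$, starting from $h_0\coloneqq h$. Given $h_j$, put $d\coloneqq(1-|h_j|)^{1/2}$. Since $d$ commutes with $D$, the hypothesis of Proposition \ref{prop:glue} holds for $b_1=b_2=d$ and $c=d^4$, with $y=1$. Let $x$ be the resulting element for the set $dSd\cup\{h_jd^2\}$, and put $h_{j+1}\coloneqq h_j+dxd$. Then
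\begin{equation}\label{eq:drift}
 |\tau(a(h_{j+1}-h_j))|\leq110\delta^4\|a\|,\qquad a\in S,\ \tau\in X^\omega.
\end{equation}
Since $\tau(d^4)\geq\frac14\tau(1-h_j^2)^2$, we also have
\[
 \tau(1-h_{j+1}^2)\leq\tau(1-h_j^2)-\tfrac18\delta^2\tau(1-h_j^2)^2+330\delta^4.
\]
Put $\theta_j\coloneqq\sup_{\tau\in X^\omega}\tau(1-h_j^2)$. The function $t-\delta^2t^2/8$ is increasing on $[0,1]$, so $\theta_{j+1}\leq\theta_j-\delta^2\eta^2/16$ as long as $\theta_j\geq\eta$. Hence $\theta_j<\eta$ for some $j\leq16/(\delta\eta)^2$. For this $j$, \eqref{eq:drift} gives $|\tau(a(h_j-h))|\leq1760\delta^2\eta^{-2}\|a\|$. Choosing first $\eta$ and then $\delta$ small, we conclude by the $\epsilon$-test.
\end{proof}

\begin{corollary}\label{cor:sign}
For every self-adjoint $a\in\Q$ there is a symmetry $u\in\Q$ with $ua=|a|$. Consequently, $\Q$ has real rank zero, and every unitary in $\M^\omega$ lifts to a unitary in $\ell^\infty(\M)$.
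\end{corollary}

\begin{proof}
Proposition \ref{prop:symmetry}, applied to $\chi(a/\epsilon)$ and $S=\{a\}$, gives a symmetry $u$ with $\tau(|a|-ua)\leq\epsilon$ on $X^\omega$. By the $\epsilon$-test we may take $\epsilon=0$. Since
\[
 2\tau(|a|-ua)=\|(1-u)a_+^{1/2}\|_{2,\tau}^2+\|(1+u)a_-^{1/2}\|_{2,\tau}^2,
\]
we get $ua=|a|$. The self-adjoint elements $a+\epsilon u=u(|a|+\epsilon)$ are invertible for $\epsilon>0$, so $\Q$ has real rank zero.

Given a unitary $v\in\M^\omega$, take $D=C^*(v)$ and $a=\im v$. Then $v=\exp(iu\arccos(\re v))$, and exponentials lift.
\end{proof}

\begin{proposition}\label{prop:comparison}
Let $p,q\in\Q$ be projections and let $\kappa\geq0$. Suppose that
\begin{equation}\label{eq:comparison}
 \sigma(ap)\leq\sigma(aq)+\kappa\sigma(a)
\end{equation}
for all $a\in D_+$ and all $\sigma\in T(\M^\omega)$ with $\sigma|_\M\in X$. Then there is a partial isometry $v\in q\Q p$ with $\tau(p-v^*v)\leq\kappa$ for all $\tau\in X^\omega$.
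\end{proposition}

\begin{proof}
Replacing $\M$, $D$, $p$, $q$ and $\kappa$ by $M_2(\M)$, $D\otimes1_2$, $p\oplus0$, $0\oplus q$ and $\kappa/2$, we may assume that $pq=0$. By the $\epsilon$-test, some partial isometry $v\in q\Q p$ minimises $\theta\coloneqq\sup_{\tau\in X^\omega}\tau(p-v^*v)$. Suppose that $\theta>\kappa$. As $v$ commutes with $D$, the projections $p'\coloneqq p-v^*v$ and $q'\coloneqq q-vv^*$ again satisfy \eqref{eq:comparison}.

We check the hypothesis of Proposition \ref{prop:glue} for $b_1=q'$, $b_2=p'$ and $c=p'-\kappa$. Fix $\tau$ and $B$, omit $\pi_\tau$ from the notation, and let $E$ be the centre-valued trace of $P\coloneqq N_\tau\cap B'$. Each positive central element of $P$ is a finite sum of products $ez$, where $e$ is a central projection of $B$ and $z\in Z(N_\tau)_+$. By (F1), $\tau(z\,\cdot)$ is a multiple of a trace whose restriction to $\M$ lies in $X$. By Kaplansky's density theorem, \eqref{eq:comparison} for this trace extends to $a=e$. Thus $E(p')\leq E(q')+\kappa$. The comparison theorem in $P$ gives a partial isometry $w\in q'Pp'$ with
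\[
 E(w^*w)=\min\{E(p'),E(q')\}\geq E(p')-\kappa.
\]
Put $y\coloneqq w+w^*$. Then $q'yp'=w$, and $B$, $y$, $p'$ and $q'$ generate a finite dimensional algebra, as required.

For $0<\delta\leq1$, let $x\in\Q$ be given by Proposition \ref{prop:glue}. Since $\Q$ has real rank zero, Lemma \ref{lem:partial} applies to $q'xp'$ and gives a partial isometry $v'\in q'\Q p'$ with $\tau(v'^*v')\geq\frac12\delta^2(\tau(p')-\kappa)-111\delta^4$ on $X^\omega$. Therefore
\[
 \tau(p'-v'^*v')\leq\theta-\tfrac12\delta^2(\theta-\kappa)+111\delta^4,\qquad\tau\in X^\omega.
\]
For small $\delta$, the partial isometry $v+v'$ contradicts the minimality of $\theta$.
\end{proof}

\section{Classification and regularity}\label{sec:classification}

We now prove the theorems from the overview, starting with projections and traces, then morphisms, and finally amenable algebras.

\subsection{Projections and traces}

\begin{theorem}\label{thm:regular}
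Let $(\M,X)$ be a type {\rm II}$_1$ factorial tracially complete $C^*$-algebra of real rank zero, and let $(\mathcal N,Y)$ be either $(\M,X)$ or $(\M^\omega,X^\omega)$. Then projections $p,q\in\mathcal N$ with $\tau(p)\leq\tau(q)$ for all $\tau\in Y$ satisfy $p\precsim q$. Moreover, $T(\mathcal N)=Y$ and $\mathcal N$ has stable rank one.
\end{theorem}

\begin{proof}
Suppose that $p,q\in\M$ are projections with $\tau(p)\leq\tau(q)+\kappa$ on $X$, where $\kappa\geq0$, and let $\epsilon>0$. Proposition \ref{prop:comparison} with $D=\mathbb C$, together with \eqref{eq:sup}, gives a contraction $b\in q\M p$ with $\tau(p-b^*b)\leq\kappa+\epsilon/2$ on $X$. By Lemma \ref{lem:partial}, there is a partial isometry $v\in q\M p$ with
\begin{equation}\label{eq:almost}
 \tau(p-v^*v)\leq\kappa+\epsilon,\qquad\tau\in X.
\end{equation}

For comparison in $\M$, apply this repeatedly with $\kappa=0$ and $\epsilon=2^{-n}$, each time to the parts of $p$ and $q$ not yet used. The resulting partial isometries have orthogonal sources and orthogonal ranges, and their sum converges in $\|\cdot\|_{2,X}$ to a partial isometry witnessing $p\precsim q$.

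For comparison in $\M^\omega$, lift $p$ and $q$ to sequences of projections $p_n$ and $q_n$. By \eqref{eq:sup}, $\kappa_n\coloneqq\max\{0,\sup_{\tau\in X}\tau(p_n-q_n)\}$ tends to $0$ along $\omega$. The partial isometries given by \eqref{eq:almost} for $p_n$, $q_n$, $\kappa_n$ and $\epsilon=1/n$ then witness $p\precsim q$.

The same arguments apply to matrix algebras. Since $Y$ is faithful, projections over $\mathcal N$ which agree on $Y$ are equivalent. So $\mathcal N$ has cancellation of projections, which together with real rank zero gives stable rank one (\cite[Section III.2]{BH82}).

Finally, suppose that $\sigma\in T(\mathcal N)\setminus Y$. By the Hahn--Banach theorem there is a self-adjoint $a$ with $\sigma(a)>0>\sup_{\tau\in Y}\tau(a)$. By real rank zero and scaling, we may assume that the spectrum of $a$ consists of integers. Then $a_+$ and $a_-$ are finite sums of projections. Let $p$ and $q$ be the corresponding direct sums in a matrix algebra over $\mathcal N$. Comparison gives $p\precsim q$, whence $\sigma(a)\leq0$, a contradiction.
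\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The implications (iv)$\Rightarrow$(i)$\Rightarrow$(ii) are trivial. Each of (ii) and (iii) implies that $(\M,X)$ is balanced, by Section \ref{sec:balancing}, and hence that $\M$ has real rank zero, by Theorem \ref{thm:rr0}. Real rank zero implies (iv) by Theorem \ref{thm:regular}. It also implies (iii): apply Lemma \ref{lem:centred} with $p=1$, lift the resulting symmetry to a sequence of symmetries, and use \eqref{eq:sup}.
\end{proof}

\begin{example}
Let $N$ be a II$_1$ factor and $\Omega$ a non-empty compact Hausdorff space. The powers of a Haar unitary in $N$ tend weakly to zero in $L^2(N)$, and every element of the trivial $W^*$-bundle $C_\sigma(\Omega,N)$ has compact range in $L^2(N)$. So this bundle is uniformly diffuse, and Theorems \ref{thm:B} and \ref{thm:D} apply to it. For $\Omega=[0,1]$ and $N=L(\mathbb F_2)$ it does not have CPoU (\cite[Example 6.6]{TC}). For a different approach to projections in trivial bundles, through continuous selection and the topology of unitary groups, see \cite{FV25,Je25}.
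\end{example}

\subsection{Existence and uniqueness for morphisms}

Uniqueness follows from Connes' $2\times2$ matrix trick.

\begin{proposition}\label{prop:uniqueness}
Let $(\M,X)$ be as in Theorem \ref{thm:regular} and let $A$ be a unital separable $C^*$-algebra. Suppose that $\phi,\psi\colon A\to\M^\omega$ are unital $^*$-homomorphisms such that, for every $\tau\in X^\omega$, the traces $\tau\circ\phi$ and $\tau\circ\psi$ are equal and uniformly amenable. Then $\phi$ and $\psi$ are unitarily equivalent.
\end{proposition}

\begin{proof}
Let $D\coloneqq(\phi\oplus\psi)(A)\subseteq M_2(\M^\omega)$. At the trace $\tau\otimes\mathrm{tr}_2$, it generates the hyperfinite algebra $\pi_{\tau\circ\phi}(A)''$. The projections $p\coloneqq1\oplus0$ and $q\coloneqq0\oplus1$ commute with $D$. They satisfy \eqref{eq:comparison} with $\kappa=0$, because $T(\M^\omega)=X^\omega$. The non-zero entry of the partial isometry from Proposition \ref{prop:comparison} is an isometry $u\in\M^\omega$ with $u\phi(a)=\psi(a)u$ for all $a\in A$. It is unitary since $X^\omega$ is faithful.
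\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Assume (i), so that $\M$ has real rank zero by Theorem \ref{thm:B}. Uniqueness follows from Proposition \ref{prop:uniqueness} and the lifting of unitaries in Corollary \ref{cor:sign}. For existence we follow the scheme of \cite[Section 9]{TC}.

Let $f\in\Aff(X)$ with $0\leq f\leq1$. Applying (F2) with tolerances tending to zero gives a self-adjoint contraction $h\in\M^\infty$ with $\tau(h)=2f(\tau|_\M)-1$ on $X^\infty$. Proposition \ref{prop:symmetry}, with $D=\mathbb C$, then gives a projection in $\M^\infty$ whose trace is $f(\tau|_\M)$.

Fix a finite set $\F\subseteq A$ and $\epsilon>0$. As $X$ is a Choquet simplex, \cite[Theorem 2.2]{TC} provides $\tau_1,\dots,\tau_l\in X$ and non-negative $f_1,\dots,f_l\in\Aff(X)$ with sum $1$ such that
\[
 \Big|\gamma(\tau)(a)-\sum_if_i(\tau)\gamma(\tau_i)(a)\Big|<\epsilon,\qquad a\in\F,\ \tau\in X.
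\]
Since $\gamma(\tau_i)$ is amenable, there is a u.c.p.\ map $\psi_i\colon A\to M_{k_i}$ which is $\epsilon$-multiplicative on $\F$ in $2$-norm and has $|\mathrm{tr}_{k_i}(\psi_i(a))-\gamma(\tau_i)(a)|<\epsilon$ for $a\in\F$. By the previous paragraph and Theorem \ref{thm:regular}, we can successively choose mutually orthogonal projections $p_{i,j}\in\M^\infty$, for $1\leq j\leq k_i$, with traces $f_i(\tau|_\M)/k_i$. They sum to $1$ and are equivalent for fixed $i$. So there is a unital $^*$-homomorphism $\iota\colon\bigoplus_iM_{k_i}\to\M^\infty$ with $\tau\circ\iota=\sum_if_i(\tau|_\M)\mathrm{tr}_{k_i}$.

On $\F$, the u.c.p.\ map $\iota\circ\bigoplus_i\psi_i$ is $\epsilon$-multiplicative in $\|\cdot\|_{2,X^\infty}$ and realises $\gamma(\tau|_\M)$ up to $2\epsilon$. Apply the $\epsilon$-test, with one variable of norm at most $\|a\|$ for each $a$ in a countable dense unital $\mathbb Q[i]$-$^*$-subalgebra of $A$. The tracial conditions have the permitted form by (F2). We obtain a unital $^*$-homomorphism $\Phi\colon A\to\M^\infty$ with $\tau\circ\Phi=\gamma(\tau|_\M)$ for all $\tau\in X^\infty$.

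If $r\colon\mathbb N\to\mathbb N$ tends to infinity, the reindexing endomorphism $r^*$ of $\M^\infty$ fixes $\M$. Hence $r^*\circ\Phi$ and $\Phi$ agree on traces, and they are unitarily equivalent by Proposition \ref{prop:uniqueness}. This and the lifting of unitaries are the hypotheses of \cite[Theorem 5.11]{TC}, whose conclusion is that $\Phi$ is unitarily equivalent to a map $\phi$ with values in $\M$. This $\phi$ is as required.

Conversely, assume (ii) and let $a\in\M$ and $\epsilon>0$. Put $h\coloneqq\re a$ and $A_0\coloneqq C^*(1,h)$, and let $\sigma$ be the trace on $\mathbb C^2$ with equal weights. Existence gives $\phi\colon A_0\otimes\mathbb C^2\to\M$ with $\tau\circ\phi=\tau|_{A_0}\otimes\sigma$. By uniqueness for $A_0$, we may assume that $\|\phi(h\otimes1)-h\|_{2,X}<\epsilon$. The symmetry $w\coloneqq\phi(1\otimes(1,-1))$ then satisfies $\re\tau(a^*w)=\tau(hw)\geq-\epsilon$ on $X$. So $(\M,X)$ is balanced, and Theorem \ref{thm:rr0} gives (i).
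\end{proof}

The maps in Theorem \ref{thm:D} are exactly the unital tracially nuclear $^*$-homomorphisms (\cite[Theorem 4.9]{TC}). The version with a $2$-norm separable tracially complete domain follows by restricting to a $2$-norm dense, norm separable subalgebra and extending by continuity (\cite[Corollary 3.29]{TC}).

\subsection{Amenable algebras}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose that $\M$ has finite real rank, and hence real rank zero. For a finite set $\F\subseteq\M$, let $D\coloneqq C^*(1,\F)$. Each $D_\tau$ is a von Neumann subalgebra of a semidiscrete tracial von Neumann algebra, so it is hyperfinite by Connes' theorem. Proposition \ref{prop:symmetry}, with $h=0$ and $S=\F$, gives property $\Gamma$. Conversely, property $\Gamma$ implies that $\M^\omega$ has real rank zero (\cite[Theorem 1.4 and Proposition 7.2]{TC}), so Theorem \ref{thm:B} applies. The equivalence of property $\Gamma$ with the McDuff property and with hyperfiniteness, and the resulting isomorphism with $(\R_X,X)$, are \cite[Theorems B and C]{TC}.
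\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The completion is $2$-norm separable, factorial and amenable (\cite[Proposition 3.23 and Corollary 4.10]{TC}). It is of type II$_1$ because $A$ has no finite dimensional representations. By Proposition \ref{prop:ranks}, $(A,T(A))$ is balanced, and hence so is the dense image of $A$ in the completion. Now Lemma \ref{lem:transfer}, Theorem \ref{thm:rr0} and Theorem \ref{thm:C} apply. Property $\Gamma$ for the completion is uniform property $\Gamma$ for $A$ (\cite[Proposition 5.20]{TC}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
The algebra $A\coloneqq C(\Omega)\rtimes G$ is unital, separable and nuclear. It has no finite dimensional representations, as there are no finite orbits. Write $u_g$ for the canonical unitaries and let $\tau\in T(A)$. If $f\in C(\Omega)_+$ is supported in an open set $U$ with $gU\cap U=\emptyset$, then $\tau(fu_g)=\tau(f^{1/2}u_gf^{1/2})=0$. By freeness and a partition of unity, $\tau(fu_g)=0$ for all $f\in C(\Omega)$ and $g\neq1$. Thus $T(A)$ is identified with $X$, which is non-empty by amenability.

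If $H\subseteq G$ is finite and $g\notin H^{-1}$, then $\tau(au_g)=0$ for all $\tau\in T(A)$ and all $a\in\sum_{h\in H}C(\Omega)u_h$. Since $G$ is infinite and such elements $a$ are dense, the completion of $A$ is uniformly diffuse. As in the previous proof, it is also separable, amenable, factorial and of type II$_1$. Theorems \ref{thm:B} and \ref{thm:C} complete the proof.
\end{proof}

\end{document}
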